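\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Global $L^2$ solutions below the ground state]{On global well-posedness in $L^2$ below the ground state for the critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the focusing $L^2$-critical gKdV equation $\partial_tu+(u_{xx}+u^5)_x=0$ is globally well-posed for every real initial datum in $L^2(\R)$ whose mass is less than that of the ground state. The space is scaling critical and the mass threshold is sharp. This settles the global existence part of the ground state conjecture for this equation. The main step is to split a solution into a part which is Gevrey regular in time and a part which satisfies global space-time bounds. As a consequence, the energy truncated at frequency $K$ is controlled for times of order $\exp(K^2)$, which is long enough to reach the critical space.
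\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
We study real-valued solutions of
\begin{equation}\label{CP}\tag{gKdV}
\partial_tu+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in L^2(\R).
\end{equation}
The mass and, for $H^1$ data, the energy are conserved:
$$M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac16\int u^6.$$
The equation and the mass are invariant under translations, under the reflection $(t,x)\mapsto(-t,-x)$, and under the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$.

Kenig, Ponce and Vega \cite{KPV} showed that \eqref{CP} is locally well-posed in $L^2$, in the class $C_tL^2_x\cap L^5_xL^{10}_t$, and that small data scatter. Since $L^2$ is critical, the local existence time depends on the profile of $u_0$, so conservation of mass does not give global existence.

The ground state $Q(x)=3^{1/4}\cosh^{-1/2}(2x)$ has mass $M(Q)=\sqrt3\pi/2$. It determines the sharp constant in the inequality \cite{W}
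\begin{equation}\label{GN}
\int f^6\le3\Big(\frac{M(f)}{M(Q)}\Big)^2\int f_x^2 .
\end{equation}
Thus $H^1$ solutions with $M(u_0)<M(Q)$ are global and bounded in $H^1$. Blow-up occurs above this mass \cite{Me,MMR1}, and there is a finite time blow-up solution with mass exactly $M(Q)$ \cite{MMR2}.

\subsection{Overview of the global theory below the ground state}
It is conjectured that all $L^2$ solutions with $M(u_0)<M(Q)$ are global and scatter; see \cite[Conjecture 1.4]{KKSV} and \cite{DG}. In this mass range, global existence in $H^s$ was obtained for $s>3/4$ by Fonseca, Linares and Ponce \cite{FLP}, for $s>3/5$ by Farah \cite{F}, and for $s>6/13$ by Miao, Shao, Wu and Xu \cite{MSWX}. The last two works use the $I$-method of \cite{CKSTT1}.

At the critical regularity, Killip, Kwon, Shao and Visan \cite{KKSV} reduced the conjecture to the exclusion of almost periodic solutions. Dodson \cite{D2} excluded them for the defocusing equation, using a monotonicity formula of Tao \cite{T}. For the focusing equation, Dodson and Gavrus \cite{DG} proved that a solution with $M(u_0)<M(Q)$ cannot stay close to the soliton manifold.

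\subsection{Main result}
\begin{theorem}\label{MT}
Let $u_0\in L^2(\R)$ be real-valued with $\|u_0\|_{L^2}<\|Q\|_{L^2}$. Then the solution $u$ of \eqref{CP} is global. Moreover, for all $\epsilon>0$ and $T\ge1$,
\begin{equation}\label{growth}
\|u\|_{L^5_xL^{10}_t(\R\times[-T,T])}^5\le C(u_0,\epsilon)\,T^{1+\epsilon}.
\end{equation}
\end{theorem}

\noindent{\it Comments on Theorem \ref{MT}:}

{\it 1. Sharpness and scope.} By \cite{MMR2}, the theorem fails when $\|u_0\|_{L^2}=\|Q\|_{L^2}$. We do not prove the scattering part of the conjecture. The argument is designed to work even if non-dispersing solutions exist below the ground state mass.

{\it 2. Continuation after blow-up.} In the stable regime of \cite{MMR1}, a blow-up solution satisfies
$$u(t)-\lambda(t)^{-1/2}Q\big((\cdot-x(t))/\lambda(t)\big)\to u^*\ \text{ in }L^2,\qquad\lambda(t)\to0,$$
as $t\to T$. Lan \cite{L} showed that the saturated approximations select, after time $T$, the solution issued from $u^*$. That solution is global because $u^*$ is small. Any decomposition of the above form gives $M(u^*)=M(u_0)-M(Q)$. By Theorem \ref{MT}, the solution issued from $u^*$ is therefore global whenever $M(u_0)<2M(Q)$, with no further smallness or regularity of $u^*$. We make no claim about the saturated limit in this generality.

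{\it 3. Strategy.} Suppose that a solution reaches frequency $2^n$ in bounded time. After rescaling this frequency to $1$, it lives for a time $T\sim2^{3n}$. We control its energy below frequency $K\sim(\log T)^{1/2}\sim\sqrt n$. It follows that the datum carries mass $\gtrsim K^{-2}\sim1/n$ near frequency $2^nK$. This is impossible because $\sum1/n=\infty$.

To take $K$ this small we need errors below $\exp(-K^2)$. Analyticity in space would only give $\exp(-cK)$. However, a free wave of frequency $K$ has time frequency $K^3$, so Gevrey regularity \emph{in time} is enough. We prove it, up to a remainder with global space-time bounds, for solutions whose mass is too small to contain two non-scattering pieces.

{\it 4. Earlier ideas.} Truncated energies come from \cite{CKSTT1}, and long-time estimates for high frequencies from \cite{D1,D2}. Section \ref{S5} combines the idea of determining modes \cite{FP}, the use of both Duhamel formulas as in \cite{CKSTT2}, and the parameter trick for time regularity \cite{A}. That time regularity makes energy exchange exponentially small is familiar from averaging theory \cite{N}. Lemma \ref{Lsm} is a variant of Kato's smoothing argument \cite{Ka}. Section \ref{S62} is auxiliary and adapts \cite{T,D2}.

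\subsection{Notation}
We write $\|\cdot\|_2$ for the $L^2$ norm in one variable and $\|\cdot\|_{p,q}$ for the $L^p_xL^q_t$ norm. For $\Omega\subset\R^2$ we set $\|f\|_{S(\Omega)}=\|\one_\Omega f\|_{5,10}$. A time interval is identified with the corresponding slab in $\R^2$. Let
$$W(t)=e^{-t\partial_x^3},\qquad \cD_{t_0}G(t)=-\int_{t_0}^tW(t-t')\partial_xG(t')\,dt',\quad t_0\in[-\infty,\infty].$$
Let $\psi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $N,K,L$ denote powers of $2$. With $D=-i\partial$, we set
$$P_{\le N}=\psi(D_x^3/N^3),\qquad\Pi_{\le N}=\psi(D_t/N^3).$$
We put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$, and likewise for $\Pi$. Thus $\Pi_N$ localizes the time frequency to $N^3/8\le|\tau|\le2N^3$, and $\Pi_NWg=WP_Ng$.

\section{Overview of the linear and local theory}
\subsection{Linear estimates}
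From \cite{KPV} (see \cite[Lemma 2.1]{KKSV}), the function $v=Wg+\cD_{t_0}G$ satisfies
\begin{equation}\label{lin}
\|v\|_{L^\infty_tL^2_x}+\|v\|_{5,10}+\|v_x\|_{\infty,2}+\||D_x|^{-1/4}v\|_{4,\infty}\lesssim\|g\|_2+\|G\|_{1,2}.
\end{equation}
The symbol of $\cD_{-\infty}$ is $\xi/(\xi^3-\tau+i0)$. By the residue theorem, at time frequency $\tau\ne0$ this operator is convolution in space with
\begin{equation}\label{green}
-\tfrac i3\one_{y<0}\,\tau^{-1/3}e^{iy\tau^{1/3}}+\tfrac i3\operatorname{sgn}(y)\,\xi^{-1}e^{iy\xi},
\end{equation}
where $\tau^{1/3}$ is real, $\xi^3=\tau$ and $y\operatorname{Im}\xi>0$. For $\cD_{+\infty}$, replace $-\one_{y<0}$ by $\one_{y>0}$. We call the two terms the \emph{oscillatory} and \emph{evanescent} parts. After applying $\Pi_N$, the evanescent part has space-time kernel
\begin{equation}\label{evan}
O\big(N^2\la N^3t\ra^{-20}e^{-cN|y|}\big).
\end{equation}

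For $v=Wg+\cD_{\pm\infty}G$ we have
\begin{equation}\label{linN}
N\|\Pi_Nv\|_{\infty,2}+N^{-1/4}\|\Pi_Nv\|_{4,\infty}+\|\Pi_{>N}v\|_{5,10}\lesssim\|g\|_2+\|G\|_{1,2},
\end{equation}
and this holds for each of the two parts separately. Indeed, $D_t^{-1/3}e^{ixD_t^{1/3}}v_0$ is a free wave whose datum has norm $\sqrt3\|v_0\|_{L^2_t}$. So the oscillatory part is handled by \eqref{lin} and Minkowski's inequality. For the evanescent part, the first two bounds follow from Plancherel's and Bernstein's inequalities in $t$, and the third follows by subtraction.

\subsection{Local theory and the critical mass}
We also consider
\begin{equation}\label{CPz}
\partial_tu+(u_{xx}+\zeta(t)u^5)_x=0,\qquad0\le\zeta\le1.
\end{equation}
The standard consequences of \eqref{lin} (see \cite{KPV} and \cite[Section 3]{KKSV}) are unaffected by $\zeta$. The problem is locally well-posed in $L^2$ and the mass is conserved. On an interval where the $S$ norm is bounded, the solution depends on its datum in a Lipschitz way in $L^\infty_tL^2_x\cap S$, and $H^k$ regularity persists with uniform bounds. We use two consequences, for solutions of bounded mass and small $\epsilon$.
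\begin{enumerate}
\item[(a)] If $\|P_{>1}u(t_0)\|_2\le\epsilon$, then $u$ exists for $|t-t_0|\le\epsilon^{10}$ and has $S$ norm $O(\epsilon)$ there. Indeed, the free wave has this bound.
\item[(b)] Call a solution $v$ \emph{regular on $J$} if $\|\partial_x^kv\|_{L^\infty_tL^2_x\cap S(J)}\lesssim1$ for $k\le3$; then also $\|v_t\|_{S(J)}\lesssim1$. If $\|u\|_{S(J)}\lesssim1$ and $\|P_{>1}u(t_0)\|_2\le\epsilon$ for some $t_0\in J$, then $u=v+O(\epsilon)$ in $L^\infty_tL^2_x\cap S(J)$ with $v$ regular. It suffices to take $v(t_0)=P_{\le1}u(t_0)$.
\end{enumerate}

Let $M_c>0$ be the supremum of the numbers $m$ such that all solutions of \eqref{CP} with mass at most $m$ are global with uniformly bounded $S(\R)$ norm. The next statement is \cite[Theorem 1.11]{KKSV}. Its hypothesis on the Schr\"odinger equation was proved in \cite{D1}.

\begin{theorem}\label{AP}
If $M_c<M(Q)$, there are a maximal solution $u$ of \eqref{CP} with mass $M_c$ and functions $\nu(t)>0$, $x(t)$ such that the functions $\nu(t)^{-1/2}u(t,x(t)+\cdot/\nu(t))$ form a precompact subset of $L^2$.
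\end{theorem}

\subsection{The truncated energy estimate}
Fix $0<M<\min(2M_c,M(Q))$. Given $\eta>0$ and $\Gamma,T\ge1$, we make the following assumptions.
\begin{enumerate}
\item[(H1)] $\zeta$ is supported in an interval of length $T$ and equals $1$ on a compact interval $I$. It is nondecreasing before $I$, nonincreasing after $I$, and $|\zeta^{(n)}|\le\Gamma^nn!^{5/4}$ for all $n$.
\item[(H2)] $u$ solves \eqref{CPz} on $\R$ with mass $M$. Its $S$ norm is at most $1$ on each component of $\operatorname{supp}\zeta\setminus I$, and $\sup_t\|P_{>1}u(t)\|_2\le\eta$.
\end{enumerate}
Then $u(t)=W(t)u_\pm$ for large $\pm t$. We define the frequency envelope
$$c(K;g)=\sum_{N\in2^{\mathbb Z}}\min\big(N/K,(K/N)^{1/4}\big)\|P_Ng\|_2,\qquad\text{so that }\sum_Kc(K;g)^2\lesssim\|g\|_2^2 .$$

\begin{proposition}\label{MP}
Let $\eta$ be small depending on $M$, and let $T$ be large depending on $M,\eta,\Gamma$. Under {\rm(H1)} and {\rm(H2)}, for every $K\ge(\log T)^{1/2}$,
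\begin{equation}\label{main}
\|\partial_xP_{\le K}u_+\|_2\lesssim K\,c(K;u_-)+K^{-1/2}.
\end{equation}
\end{proposition}

Sections \ref{S3}--\ref{S5} prove this proposition. There, \emph{implicit constants depend only on $M$}, while $C_\eta$ may also depend on $\eta$. By approximation, at the cost of doubling the bounds in (H2), we assume $u\in C(\R;H^k)$ for all $k$. We put $F=\zeta u^5$. By (a) and (H2), the $S$ norm of $u$ is $O(1)$ on unit intervals and on $\R\setminus I$. The assumptions are invariant under translations and the reflection.

\section{Control of the solution away from a Lipschitz curve}\label{S3}
Each side of a median of $u(t)^2$ carries mass $M/2<M_c$. We use this to bound $u$ in cones whose vertices lie on a Lipschitz curve. Fix $M/2<m_1<m_2<M_c$ and write
$$\Omega(\lambda,R)=\{(t,x):x\ge\lambda|t|+R\}.$$

\subsection{Comparison with a scattering solution}
In such a cone, slow waves are determined from time $0$ and fast waves from the past.

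\begin{lemma}\label{Lloc}
Let $\lambda,\rho\ge1$, $0<\delta\le1$, $\Omega=\Omega(\lambda,R)$ and $\Omega'=\Omega((1+\delta)\lambda,R+\rho)$. Let $P^{\rm lo}=1-P^{\rm hi}$ be a standard smooth cutoff, equal to $1$ for $3\xi^2\le(1+\frac\delta3)\lambda$ and to $0$ for $3\xi^2\ge(1+\frac{2\delta}3)\lambda$. Let $J$ be a closed interval, $t_1=\inf J$, and let $t_*$ be the point of $J$ nearest to $0$.

Suppose that $w_t+w_{xxx}+G_x=0$ on $J$, that $\|w\|_{L^\infty_tL^2_x}\lesssim1$, and that $\|\one_{J'}G\|_{1,2}\lesssim1$ for unit intervals $J'$. Set
\begin{align*}
g={}&P^{\rm lo}\big[W(t-t_*)(\one_\Omega w)(t_*)+\cD_{t_*}(\one_\Omega G)\big]\\
&+P^{\rm hi}\big[W(t-t_1)w(t_1)+\cD_{t_1}(\one_\Omega G)\big].
\end{align*}
Then $|w-g|\lesssim\delta^{-21}(x-\lambda|t|-R)^{-10}$ on $\Omega'\cap J$, and
\begin{equation}\label{loc}
\|\one_{\Omega'\cap J}w\|_{L^\infty_tL^2_x\cap S}\lesssim\|(\one_\Omega w)(t_*)\|_2+\|P^{\rm hi}w(t_1)\|_2+\|\one_{\Omega\cap J}G\|_{1,2}+\delta^{-30}\rho^{-1}.
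\end{equation}
\end{lemma}

We also use this lemma for $w=u$ and $J=\R$, reading $W(t-t_1)w(t_1)$ as $W(t)u_-$.

\begin{proof}
The difference $w-g$ consists of contributions from points $(t',x')\notin\Omega$. Let $(t,x)\in\Omega'$ and put
$$d=x-\lambda|t|-R\ge\rho+\delta\lambda|t|,\qquad d'=\lambda|t'|+R-x'>0.$$
The phase $\phi=(x-x')\xi+(t-t')\xi^3$ satisfies
$$\phi'=d+d'+\lambda(|t|-|t'|)+3\xi^2(t-t').$$
In the low frequency terms, $t'$ lies between $t_*$ and $t$. Hence $|t-t'|=|t|-|t'|\le d/(\delta\lambda)$ and $\phi'\ge d/3+d'$. In the high frequency terms, $t'\le t$, so $\phi'\ge d+d'+(3\xi^2-\lambda)(t-t')$. In both cases
$$\phi'\gtrsim d+d'+\delta\la\xi\ra^2|t-t'|.$$
The $k$-th derivatives of the cutoffs are $O((\delta\la\xi\ra)^{-k})$. Each integration by parts in $\xi$ therefore gains $(\delta\la\xi\ra\phi')^{-1}$, and the kernels are $O(\delta^{-20}(d+d'+\delta|t-t'|)^{-20})$. Since $G$ is bounded in $L^1_{t,x}$ on unit intervals, the pointwise bound follows.

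On $\Omega'$ we have $d\gtrsim\rho+\delta(|t|+|x-R|)$, so $w-g$ contributes the last term in \eqref{loc}. The symbols of $P^{\rm lo}$ and $P^{\rm hi}$ have uniformly bounded variation, and the Hilbert transform in $x$ is bounded on $L^5_xL^{10}_t$. Thus these operators are uniformly bounded on that space, and \eqref{lin} gives the other terms.
\end{proof}

\begin{lemma}\label{Lcomp}
Let $\lambda\ge\eta^{-2}$, $\Theta\ge1$ and $\ell=\log_2(2\Theta)$. Let $J\subset I$ have length at most $\Theta$ and have $0$ as an endpoint. Suppose that $\|(\one_{\Omega(\lambda,R)}u)(t)\|_2^2\le m_1$ for $t\in J$. Then there is a regular solution $v$ on $J$ such that
$$\|v(0)\|_2\le\|u(0)\|_{L^2(x\ge R)}+C\eta,\qquad\|\one_{\Omega'\cap J}(u-v)\|_{L^\infty_tL^2_x\cap S}\lesssim\eta,$$
where $\Omega'=\Omega\big((1+C_\eta\ell^{-2})\lambda,\,R+C_\eta\ell^{100}\big)$.
\end{lemma}

\begin{proof}
Let $\delta=\ell^{-3}$, $\rho=\delta^{-30}/\eta$ and $\Omega_j=\Omega((1+\delta)^j\lambda,R+j\rho)$. Choose $A=A(M)$ such that $A-1$ bounds the $S$ norm of $u$ on unit intervals, and also the $S(\R)$ norm of every solution of \eqref{CP} with mass at most $m_2$.

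Suppose that $\|u\|_{S(\Omega_j\cap J')}\le2A$ for an interval $J'\subset J$, and let $t_*$ be its endpoint nearest to $0$. Let $v$ solve \eqref{CP} with $v(t_*)=\chi P_{\le1}u(t_*)$. Here $\chi(x)$ is a cutoff with bounded derivatives, supported in the slice of $\Omega_j$ at time $t_*$ and equal to $1$ on that of $\Omega_{j+1}$. The mass of $v$ is at most $m_2$, so $v$ is regular on $\R$. Since $\lambda\ge\eta^{-2}$, the difference $w=u-v$ satisfies $\|P^{\rm hi}w(t)\|_2\lesssim\eta$ at all times, for each of the cutoffs used below.

Split $J'$ into $O(1)$ intervals $J_1,J_2,\dots$, ordered away from $t_*$, on which $\|u\|_{S(\Omega_j\cap J_i)}+\|v\|_{S(J_i)}$ is less than a small constant. Set
$$\alpha_{i,k}=\|\one_{\Omega_k\cap J_i}w\|_{L^\infty_tL^2_x\cap S},\qquad\alpha_{0,k}=\|(\one_{\Omega_k}w)(t_*)\|_2 .$$
For $k>j$ we have $\alpha_{0,k}\lesssim\eta$ and $\alpha_{i,k}\lesssim1$, and \eqref{loc} gives
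$$\alpha_{i,k+1}\le C(\alpha_{i-1,k}+\eta)+\tfrac12\alpha_{i,k}.$$
Iterate this $O(\log(1/\eta))$ times for each successive $i$. We obtain an integer $p=p(M,\eta)$ with $\|\one_{\Omega_{j+p}\cap J'}w\|_{L^\infty_tL^2_x\cap S}\lesssim\eta$. In particular, $\|u\|_{S(\Omega_{j+p}\cap J')}\le A$.

By induction on $k$, it follows that $\|u\|_{S(\Omega_{kp}\cap J')}\le A$ whenever $|J'|\le2^k$. A last application with $J'=J$ gives the required $v$. We have used at most $C_\eta\ell$ of the cones $\Omega_j$, which gives the stated $\Omega'$.
\end{proof}

\begin{lemma}\label{Lmass}
Let $\mu_t(x)=\int_x^\infty u(t)^2$. There are $C_*=C_*(M)$ and $\lambda,R_0\le C_\eta$, with $\lambda\ge\eta^{-2}$, such that
\begin{equation}\label{transp}
\mu_t(x+\lambda|t-s|+R_0)\le\mu_s(x)+C_*\eta\qquad(s,t\in I,\ x\in\R).
\end{equation}
\end{lemma}

\begin{proof}
Take $R_0=1/\eta$. We prove by induction on $\Theta=1,2,4,\dots$ that \eqref{transp} holds for $|t-s|\le\Theta$ with a slope $\lambda_\Theta$. For $\Theta=1$, take $\lambda_1=\eta^{-2}$. By (b) we may replace $u$ by a regular solution $v$. We then test
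\begin{equation}\label{kato}
(\partial_t+\partial_x^3)v^2=\partial_x\big(3v_x^2-\tfrac53v^6\big)
\end{equation}
against a smooth step of width $R_0$, which gives an error $O(\eta)$.

Now let $\Theta<|t-s|\le2\Theta$. With $\ell=\log_2(4\Theta)$, set
$$\lambda_{2\Theta}=(1+C_\eta\ell^{-2})\lambda_\Theta+(R_0+C_\eta\ell^{100})/\Theta,\qquad y=x+\lambda_{2\Theta}|t-s|+R_0.$$
Suppose first that $\mu_s(x)\le M/2$. Two applications of the induction hypothesis give, for $t'$ between $s$ and $t$,
$$\mu_{t'}(x+\lambda_\Theta|t'-s|+2R_0)\le M/2+2C_*\eta\le m_1.$$
Lemma \ref{Lcomp} and conservation of mass for $v$ yield $\mu_t(y)\le\mu_s(x)+C\eta$. Here $C$ does not depend on $C_*$, so we may take $C_*\ge C$.

If $\mu_t(y)\ge M/2$, the reflected argument starting from $(t,y)$ gives $M-\mu_s(x)\le M-\mu_t(y)+C_*\eta$, which is the same inequality. In the remaining case $\mu_t(y)<M/2<\mu_s(x)$ and there is nothing to prove. Finally, $\sup_\Theta\lambda_\Theta\le C_\eta$ by the recursion.
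\end{proof}

\subsection{The curve and the cone norms}
Choose $L$ with $L\le(\log T)^{1/1000}<2L$. For large $T$ we have $\lambda\le L/100$. For $s\in I$ choose $x_s$ with $\mu_s(x_s)=M/2$, and define
$$X(t)=\inf_{s\in I}\,(x_s+\lambda|t-s|),\qquad t\in\R.$$
This function is $\lambda$-Lipschitz. By \eqref{transp},
\begin{equation}\label{half}
\mu_s(X(s))\ge M/2,\qquad\mu_s(X(s)+R_0)\le M/2+C_*\eta\qquad(s\in I).
\end{equation}
We introduce
$$\cC_s=\{(t,x):|t-s|\le1+|x-X(s)|/L\},\qquad\|f\|_{p,q,*}=\sup_{s\in\R}\|\one_{\cC_s}f\|_{p,q},$$
and write $\|f\|_Z=\|f\|_{4,\infty,*}$. The translate of $\cC_s$ by $(\sigma,y)$ is covered by the cones $\cC_{s+n}$ with $n\in\mathbb Z$, $|n|\lesssim1+|\sigma|+|y|$. Hence
\begin{equation}\label{temp}
\|f(\cdot+\sigma,\cdot+y)\|_{p,q,*}\lesssim(1+|\sigma|+|y|)\|f\|_{p,q,*}.
\end{equation}
In particular, for $N\ge1$, the operators $\Pi_{\le N}$ are uniformly bounded in these norms and the usual bounds for time derivatives hold.

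\begin{proposition}\label{Pcone}
We have
$$\|u\|_{5,10,*}\lesssim1,\qquad\|\Pi_{>N}F\|_{1,2,*}\lesssim\eta\ \ (N\ge L/4),\qquad\|\Pi_{\le L}u\|_Z\lesssim L^{1/4}.$$
\end{proposition}

\begin{proof}
{\bf Step 1. The first two bounds.} Let $\widehat\cC_s=\{|t-s|\le100(1+|x-X(s)|/L)\}$. If $s\notin I$, then $\widehat\cC_s\cap I\subset\widehat\cC_{s'}$, where $s'$ is the nearest endpoint of $I$. So it suffices to construct the following covering for $s\in I$. Consider these regions:
\begin{itemize}
\item the slab $|t-s|\le200$;
\item the two components of $\R\setminus I$, each enlarged by $1$;
\item for $\Theta=T$ and for $\Theta=\Theta_1:=(\log T)^{101}$, the four parts (left or right, past or future) of
$$\{t\in I,\ |t-s|\le\Theta,\ |x-X(s)|\ge C_\eta(|t-s|+\log^{100}\Theta)\}.$$
\end{itemize}
On each region, $u=v+O(\eta)$ in $S$ for a solution $v$ which is regular on the corresponding time interval. For the first two types this is (b). For the third it follows from \eqref{half}, \eqref{transp} and Lemma \ref{Lcomp}.

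A point of $\widehat\cC_s\cap I$ with $|t-s|\ge198$ satisfies $|x-X(s)|\ge L|t-s|/300$. For large $T$, it lies in a region with $\Theta=\Theta_1$ if $|t-s|\le\Theta_1$, and in one with $\Theta=T$ if $|t-s|\ge\Theta_1/2$. Thus any two points $(t,x)$, $(t+\sigma,x)$ of $\widehat\cC_s$ with $|\sigma|\le1$ lie in a common region. We conclude that
\begin{equation}\label{big}
\sup_s\|u\|_{S(\widehat\cC_s)}\lesssim1,\qquad\|F(\cdot+\sigma,\cdot)-F\|_{1,2,*}\lesssim\eta+\Gamma|\sigma|.
\end{equation}
By \eqref{temp}, the last bound also holds for $|\sigma|\ge1$. It gives $\|\Pi_{>N}F\|_{1,2,*}\lesssim\eta+\Gamma N^{-3}\lesssim\eta$.

{\bf Step 2. The maximal function.} By translation and reflection, it suffices to work on $\cC_s\cap\{x\ge0\}$ with $(s,X(s))=(0,0)$. Apply Lemma \ref{Lloc} to $u$ with $J=\R$, $\Omega=\Omega(L/8,-3L)\subset\widehat\cC_0$, $\delta=1$ and $\rho=L$. By \eqref{big}, the resulting function has the form $g=Wg_0+\cD_{-\infty}(\one_\Omega F)$ with $\|g_0\|_2+\|\one_\Omega F\|_{1,2}\lesssim1$. Summing \eqref{linN} over $N\le L$ gives $\|\Pi_{\le L}g\|_{4,\infty}\lesssim L^{1/4}$.

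Write $\Pi_{\le L}(u-g)(t,x)$ as a weighted integral of $(u-g)(t+\sigma,x)$. If $|\sigma|\le1+x/L$, then $(t+\sigma,x)\in\Omega'$ and $|u-g|\lesssim\la x\ra^{-10}$ there. Otherwise the kernel of $\Pi_{\le L}$ is $O(\la x\ra^{-2}\la t+\sigma\ra^{-2})$. Hence
$$|\Pi_{\le L}(u-g)(t,x)|\lesssim\la x\ra^{-10}+\la x\ra^{-2}\sum_{n\in\mathbb Z}\la n\ra^{-2}\|(u-g)(\cdot,x)\|_{L^{10}(n,n+1)}.$$
The right side is bounded in $L^4_x$.
\end{proof}

\section{Linear estimates adapted to the curve}
\subsection{Estimates in cones}
Let $H_\pm=\{\pm(x-X(t))\ge-1\}$. Fast waves move to the left. So $\cD_{-\infty}$ on $H_+$ and $\cD_{+\infty}$ on $H_-$ essentially see only sources in a single cone.

\begin{lemma}\label{Lcone}
For $N>L$, $G\in L^1_xL^2_t$ and $v=\cD_{\mp\infty}G$,
$$N\|\one_{H_\pm}\Pi_Nv\|_{\infty,2,*}+N^{-1/4}\|\one_{H_\pm}\Pi_Nv\|_Z+\|\one_{H_\pm}\Pi_{>N}v\|_{5,10,*}\lesssim\|G\|_{1,2,*}.$$
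\end{lemma}

\begin{proof}
Take the upper signs and fix $s$. Let $\cC'=\{|t-s|\le9+|x-X(s)|/L\}$. The contribution of $\one_{\cC'}G$ is controlled by \eqref{linN} and \eqref{temp}.

Let $(t,x)\in\cC_s\cap H_+$ and $(t',x')\notin\cC'$. Then $|t-t'|+|x-x'|\ge1$. Moreover $x-X(s)\ge-L$, so $x'>x$ forces $|t-t'|\ge1+|x-x'|/L$. In that case the phase $(t-t')\tau+(x-x')\tau^{1/3}$ has derivative of size $|t-t'|$ for $|\tau|\ge L^3$. By integration by parts and \eqref{evan}, the kernel of $\Pi_N\cD_{-\infty}$ between the two points is $O(N^{-2}(1+|t-t'|+|x-x'|)^{-10})$.

The function $(1+|t|+|x|)^{-10}*|G|$ has $\|\cdot\|_{1,2,*}$ norm $O(\|G\|_{1,2,*})$ by \eqref{temp}. It varies by a bounded factor on unit squares. So it obeys the same bound in $\|\cdot\|_{p,q,*}$ for all $p\ge1$ and $q\ge2$. The factor $N^{-2}$ allows summation in $N$.
\end{proof}

\subsection{A global smoothing estimate}
Call $w\ge0$ a \emph{weight} if $\|w\|_{1,\infty,*}\le1$. We define
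\begin{align*}
\|f\|_Y&=\sup\{\|w^{1/2}f\|_{L^2_{t,x}}:\ w\text{ a weight}\},\\
\|G\|_\cN&=\inf\{\|G_1\|_{1,2}+\|f\|_{L^2_{t,x}}:\ G=G_1+w^{1/2}f,\ w\text{ a weight}\}.
\end{align*}
Time-independent weights show that $\|f\|_{\infty,2}\le\|f\|_Y$. The bound \eqref{temp} also holds in $Y$. Taking $w$ proportional to $|f_3f_4f_5f_6|$, we get
\begin{equation}\label{six}
\iint|f_1\cdots f_6|\le\|f_1\|_Y\|f_2\|_Y\prod_{j=3}^6\|f_j\|_Z.
\end{equation}
Similarly, $\|a^4f\|_\cN\le\|a\|_Z^4\|f\|_Y$.

\begin{lemma}\label{Lsm}
Let $v=Wg+\cD_{\pm\infty}G$, with $G$ compactly supported in time. For $N>L$,
$$N\|\Pi_Nv\|_Y+N^{-1/4}\|\Pi_Nv\|_Z+\|\Pi_{>N}v\|_{5,10}\lesssim\|g\|_2+\|G\|_\cN.$$
\end{lemma}

\begin{proof}
{\bf Step 1. An evolution in $x$.} Let $m(\tau)=\tau^{1/3}(1-\psi(2\tau/L^3))$ and
$$V(x)=e^{ixm(D_t)}v_0+\int_{-\infty}^xe^{i(x-x')m(D_t)}(w^{1/2}f)(x')\,dx',$$
where $w$ is a weight. We claim that
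\begin{equation}\label{V}
\|V\|_Y\lesssim\|v_0\|_{L^2_t}+\|f\|_{L^2_{t,x}}.
\end{equation}
By adding the two weights involved, it suffices to bound $w^{1/2}V$ in $L^2$. By approximation, we may assume that $w$ is Lipschitz with compact support. Let $\tilde w(t,x)=\sup_{|\sigma|\le1}w(t+\sigma,x)$ and
$$\varphi(t,x)=\sup\Big\{\int_{-\infty}^x\tilde w(\gamma(y),y)\,dy:\ \gamma:\R\to\R,\ \gamma(x)=t,\ |\gamma'|\le1/L\Big\}.$$
Each such path lies in $\cC_s$, where $s$ is the fixed point of the contraction $\gamma\circ X$. Hence $0\le\varphi\lesssim1$. The function $\varphi$ is Lipschitz, and extending paths by segments shows that $\varphi_x\ge\tilde w+|\varphi_t|/L$ almost everywhere. Therefore $\Phi=\la t\ra^{-4}*_t\varphi$ satisfies
$$0\le\Phi\le A\lesssim1,\qquad\Phi_x\gtrsim w,\qquad|\Phi_t|\le L\Phi_x,\qquad\Phi_x(t',x)\lesssim\la t-t'\ra^4\Phi_x(t,x).$$
At fixed $x$, it follows that
$$|\Phi(t)-\Phi(t')|\lesssim L|t-t'|\la t-t'\ra^4\,\Phi_x(t)^{1/2}\Phi_x(t')^{1/2}.$$
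The kernel of $m(D_t)$ is $O(|t|^{-4/3}\la L^3t\ra^{-10})$, so its integral against $|t|\la t\ra^4$ is $O(L^{-2})$. Schur's test gives $|\la[\Phi,m(D_t)]V,V\ra_{L^2_t}|\lesssim L^{-1}\int\Phi_x|V|^2dt$. For large $L$ we obtain
$$\frac d{dx}\int(A-\Phi)|V|^2dt\le-\frac12\int\Phi_x|V|^2dt+2A\int w^{1/2}|f||V|\,dt.$$
Integration in $x$ proves \eqref{V}. The same argument applies to integrals from $+\infty$.

{\bf Step 2. Free waves and the oscillatory part.} Since $m(\tau)=\tau^{1/3}$ for $|\tau|\ge L^3$, applying $\Pi_ND_t^{-1/3}$ to \eqref{V} gives the $Y$ bound for free waves and for sources $w^{1/2}f$. For sources in $L^1_xL^2_t$, it follows by Minkowski's inequality.

By \eqref{linN}, the other two bounds remain to be proved only for sources $w^{1/2}f$. The dual of the homogeneous case of \eqref{V} is
$$\Big\|\int_\R e^{-ix'm(D_t)}(w^{1/2}f)(x')\,dx'\Big\|_{L^2_t}\lesssim\|f\|_{L^2_{t,x}}.$$
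Together with \eqref{linN}, this gives the $L^4_xL^\infty_t$ and $L^5_xL^{10}_t$ bounds when the indicator in \eqref{green} is removed. By the Christ--Kiselev lemma \cite{CK}, an integral operator bounded from $L^2_x$ to $L^q_x$ with $q>2$, with values in Banach spaces, remains bounded after restriction to $x'<x$ or to $x'>x$. This restores the indicator.

{\bf Step 3. The evanescent part.} Let $G_n=\one_{[n,n+1)}G$. Then $\sum_n\|G_n\|_{1,2}^2\lesssim\|G\|_\cN^2$. The $Y$, $Z$ and $S$ norms of a function are bounded by the $\ell^2$ sums of its $L^\infty_xL^2_t$, $L^4_xL^\infty_t$ and $S$ norms on unit slabs. We estimate the contribution of $G_n$ by \eqref{linN} on the same and adjacent slabs, and by \eqref{evan} on the others. Young's inequality in $n$ concludes the proof.
\end{proof}

\section{Decomposition of the flow and proof of Proposition \ref{MP}}\label{S5}
\subsection{The Gevrey part}
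Let $\chi_+$ be the convolution in time of $\one_{x>X(t)}$ with $L\theta(Lt)$. Here $\theta\ge0$ is a bump function of Gevrey class $5/4$, supported in $[-1,1]$, with integral $1$. Let $\chi_-=1-\chi_+$. Then $|\partial_t^n\chi_\pm|\le(CL)^nn!^{5/4}$, and time translates of $\chi_\pm$ by at most $1/L$ are supported in $H_\pm$.

Set $N_0=L^2$, $b=\Pi_{\le N_0}u$, $h=u-b$, and
\begin{align*}
\cG G&=\chi_+\Pi_{>N_0}\cD_{-\infty}G+\chi_-\Pi_{>N_0}\cD_{+\infty}G,\\
z&=\chi_+WP_{>N_0}u_-+\chi_-WP_{>N_0}u_+.
\end{align*}
The two Duhamel formulas for $u$ give
\begin{equation}\label{h}
h=z+\cG\big(\zeta(b+h)^5\big).
\end{equation}
We use a cone norm and a stronger, global norm:
$$\|f\|_\flat=\|f\|_{5,10,*}+N_0\|f\|_{\infty,2,*},\qquad\|f\|_\sharp=\|f\|_{5,10}+N_0\|f\|_Y.$$
By Lemmas \ref{Lcone} and \ref{Lsm},
\begin{equation}\label{G}
\|\cG G\|_\flat\lesssim\|G\|_{1,2,*},\qquad\|\cG G\|_\sharp\lesssim\|G\|_\cN,\qquad\|z\|_\sharp\lesssim\eta.
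\end{equation}
On $H_\pm$ we write $\Pi_Nu=WP_Nu_\mp+\Pi_N\cD_{\mp\infty}\Pi_{>N/4}F$. Proposition \ref{Pcone} and Lemma \ref{Lcone} then give $\|\Pi_Nu\|_Z\lesssim\eta N^{1/4}$ for $N>L$. Also $\cG F=\cG\Pi_{>N_0/2}F$. Hence, for large $L$,
\begin{equation}\label{small}
\|b\|_{5,10,*}\lesssim1,\qquad\|b\|_Z\lesssim\eta N_0^{1/4},\qquad\|\cG F\|_\flat+\|h\|_\flat\lesssim\eta.
\end{equation}
We now solve \eqref{h} with the rough term $z$ removed.

\begin{lemma}\label{La}
There is $q$ with $\|q\|_\flat\lesssim\eta$ such that $a=b+q$ and $F_a=\zeta a^5$ satisfy $q=\cG F_a$ and $\|a\|_Z\lesssim\eta^{1/2}N_0^{1/4}$. Moreover, with $N_1=L^{40}$ and $e_N=\exp(-N^{11/5})$, we have for $N\ge N_1$
\begin{gather}
\|\Pi_{>N}a\|_Z+\|\Pi_{>N}\zeta\|_\infty\lesssim e_N,\label{tail1}\\
\|\Pi_{>N}F_a\|_{1,2}+\|\Pi_{>N}a\|_{5,10}+\|\Pi_{>N}a_t\|_{\infty,2}\lesssim Te_N.\label{tail2}
\end{gather}
\end{lemma}

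\begin{proof}
{\bf Step 1. A holomorphic fixed point.} Regard $p=(b,\zeta,\chi_+,\chi_-)$ as a parameter in the complex Banach space with norm
$$\|b\|_{5,10,*}+N_0^{-1/4}\|b\|_Z+\|\zeta\|_\infty+\|\chi_+\|_\infty+\|\chi_-\|_\infty.$$
We require that $\chi_\pm$ be supported in $H_\pm$, and $\zeta$ within distance $1$ of its original support. Let $p_0$ be the actual value of the parameter and let $\Psi_p(q)=\cG(\zeta(b+q)^5)$. By H\"older's inequality,
\begin{equation}\label{lip}
\|(b+q)^5-(b+q')^5\|_{1,2,*}\lesssim\big(N_0^{-1}\|b\|_Z^4+\|q\|_\flat^4+\|q'\|_\flat^4\big)\|q-q'\|_\flat.
\end{equation}
For $\|p-p_0\|<\eta$, the map $\Psi_p$ therefore has Lipschitz constant $O(\eta^2)$ on the ball $\|q\|_\flat\le\eta^{1/2}$. By \eqref{small}, $\|\Psi_p(h)\|_\flat\lesssim\|\cG F\|_\flat+\eta\lesssim\eta$. So $\Psi_p$ has a unique fixed point $q(p)$ in this ball, and $\|q(p)\|_\flat\lesssim\eta$. As a uniform limit of Picard iterates, $q(p)$ is holomorphic in $p$. Hence $\zeta(b+q(p))^5$ is holomorphic and bounded for $\|\cdot\|_{1,2,*}$. We set $q=q(p_0)$.

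{\bf Step 2. Time translations.} For $|\sigma|\le1/L$, let $p_\sigma$ be the translate of $p_0$ by $\sigma$ in time. Since $b$ has bounded time frequencies, this curve is smooth, with $\|\partial_\sigma^jp_\sigma\|\le(CN_0^3)^jj!^{5/4}$ for $j\ge1$. By uniqueness, $q(p_\sigma)=q(\cdot+\sigma,\cdot)$ for small $\sigma$.

To compute an $n$-th derivative at $\sigma=0$, we may replace $p_\sigma$ by its Taylor polynomial of degree $n$. This polynomial stays within $\eta/2$ of $p_0$ for complex $|\sigma|\le c\eta N_0^{-3}n^{-1/4}$. Cauchy's inequality yields
\begin{equation}\label{gev}
\|\partial_t^nF_a\|_{1,2,*}\lesssim(CN_0^3/\eta)^nn!^{5/4}.
\end{equation}

{\bf Step 3. Conclusion.} By \eqref{lip}, $\|F_a-F\|_{1,2,*}\lesssim\eta$. Proposition \ref{Pcone}, \eqref{gev} with $n=1$, and Lemma \ref{Lcone} give
$$\|q\|_Z\lesssim\sum_{N>N_0}N^{1/4}\min\big(\eta,\ \eta^{-1}(N_0/N)^3\big)\lesssim\eta^{5/6}N_0^{1/4}.$$
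This proves the bound on $\|a\|_Z$.

The support of $\zeta$ is covered by $O(T)$ unit slabs, so \eqref{gev} holds in $\|\cdot\|_{1,2}$ with an extra factor $T$. Likewise $\|F\|_{1,2}+\|u\|_{5,10}\lesssim T$. Differentiate $a=b+\cG F_a$ by Leibniz' rule, and use Lemma \ref{Lcone} and \eqref{linN}. For large $L$ we find
$$\|\partial_t^na\|_Z+T^{-1}\big(\|\partial_t^nF_a\|_{1,2}+\|\partial_t^na\|_{5,10}+\|\partial_t^{n+1}a\|_{\infty,2}\big)\lesssim L^{8n+8}n!^{5/4}.$$
In all these norms, and in $L^\infty$, we have $\|\Pi_{>N}f\|\lesssim(C/N^3)^n\|\partial_t^nf\|$. Optimizing in $n$ gives a factor $L^8\exp(-c(N^3/L^8)^{4/5})$. For $N\ge L^{40}$ this is at most $N\exp(-cN^{56/25})\lesssim e_N$.
\end{proof}

\subsection{The remainder}
By \eqref{G}, the bound on $\|a\|_Z$, and
$$|(a+r)^5-(a+r')^5|\lesssim(|a|^4+|r|^4+|r'|^4)|r-r'|,$$
the map $r\mapsto z+\cG(\zeta((a+r)^5-a^5))$ is a contraction on a ball $\|r\|_\sharp\le C\eta$. Let $r$ be its fixed point. Then $q+r$ solves \eqref{h}, so \eqref{lip} gives $q+r=h$. We have shown that
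$$u=a+r,\qquad\|r\|_\sharp\lesssim\eta,\qquad\|G\|_\cN\lesssim\eta\quad\text{for }G=\zeta(u^5-a^5).$$
These bounds are global in time and do not depend on $T$.

From now on we write $f_{N_1}=\Pi_{\le N_1}f$, and $f_N=\Pi_Nf$ for $N>N_1$. Fix $K\ge(\log T)^{1/2}$, so that $N_1\le K^{1/10}$ and $T\le e^{K^2}$. Set
$$y_N=N\|r_N\|_Y,\qquad\beta_N=\min\big((N/K)^2,(K/N)^{1/4}\big),\qquad\mathfrak r=\sup_{N\ge N_1}\beta_Ny_N,$$
and $\mathfrak e_\pm=\|\partial_xP_{\le K}u_\pm\|_2$.

\begin{lemma}\label{Lr}
We have $\|r_N\|_Z\lesssim\eta N^{1/4}$ for $N\ge N_1$, and
\begin{equation}\label{r}
\mathfrak r\lesssim c(K;u_-)+K^{-1}\mathfrak e_++K^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1. Linear bounds.} Let $[G]_N$ be the supremum of $|\iint G\phi|$ over all $\phi$ with time frequencies in $N^3/8\le|\tau|\le2N^3$ such that $\|\phi\|_Y\le1$ and $\|\phi\|_Z\le N^{5/4}$. The operators $\cD_{+\infty}$ and $\cD_{-\infty}$ are adjoint, and $u_+-u_-=-\int W(-t)\partial_x(G+F_a)\,dt$. Lemma \ref{Lsm} and duality give, for $N>L$,
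\begin{equation}\label{dual}
N\|\Pi_N\cD_{\pm\infty}G\|_Y\lesssim[G]_N,\qquad\|P_N(u_+-u_-)\|_2\lesssim[G]_N+\|\Pi_{>N/4}F_a\|_{1,2}.
\end{equation}

We have $r=\chi_+r^++\chi_-r^-$ with $r^\pm=\Pi_{>N_0}(Wu_\mp+\cD_{\mp\infty}G)$. By Lemma \ref{Lsm},
$$N\|\Pi_Nr^\pm\|_Y+N^{-1/4}\|\Pi_Nr^\pm\|_Z\lesssim\eta.$$
Suppose that $N'\notin[N/4,4N]$ and $\bar N=\max(N,N')\ge N_1$. In $\Pi_N(\chi_\pm\Pi_{N'}r^\pm)$ we may then replace $\chi_\pm$ by $\Pi_{>\bar N/4}\chi_\pm=O(\bar N^{-10})$. This proves the bound on $\|r_N\|_Z$. For $N>N_1$ it also gives $y_N\lesssim\eta$ and
\begin{equation}\label{y}
y_N\lesssim\sum_{N/4\le N'\le4N}\big(\|P_{N'}u_-\|_2+\|P_{N'}u_+\|_2+[G]_{N'}\big)+N^{-5}.
\end{equation}
Trivially $y_{N_1}\lesssim N_1$. In particular $\mathfrak r$ is finite.

{\bf Step 2. The nonlinear term.} We claim that for $N\ge2^{10}N_1$,
\begin{equation}\label{GNest}
[G]_N\lesssim\eta^4\sum_{N'\ge N_1}\min\big((N'/N)^3,(N/N')^{5/4}\big)y_{N'}.
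\end{equation}
Expand $\zeta$, $a$ and $r$ in $\iint G\phi$ into dyadic pieces. By Lemma \ref{La}, $\|a_{N_1}\|_Z\lesssim\eta N_1^{1/4}$, and $\|a_{N''}\|_Z+\|\zeta_{N''}\|_\infty\lesssim\eta(N'')^{-10}$ for $N''>N_1$. Every term contains a piece of $r$. Let $N'$ be the largest index of such a piece.

In \eqref{six}, place $r_{N'}$ and $\phi$ in $Y$ and the other four factors in $Z$. Summing over their indices gives the bound
$$(N')^{-1}y_{N'}\big(\eta(N')^{1/4}\big)^4=\eta^4y_{N'}.$$
This suffices when $N'\sim N$. In a nonzero term the two largest indices, counting that of $\phi$, are comparable. If $N'\ll N$, a piece of $a$ or $\zeta$ has index $\gtrsim N$, and we gain a factor $N^{-10}$. If $N'\gg N$ and a piece of $a$ or $\zeta$ has index $\gtrsim N'$, we gain $(N')^{-10}$.

In the remaining case $N'\gg N$ and a second piece $r_{N''}$ has $N''\sim N'$. We place these two pieces in $Y$ and $\phi$ in $Z$. Since $y_{N''}\lesssim\eta$, we obtain
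$$(N')^{-2}y_{N'}\,\eta\,N^{5/4}\big(\eta(N')^{1/4}\big)^3=\eta^4(N/N')^{5/4}y_{N'}.$$
This proves \eqref{GNest}. Hence $\beta_N[G]_N\lesssim\eta^4\mathfrak r$ for $N\ge2^{10}N_1$.

{\bf Step 3. Conclusion.} We have $\beta_N\|P_Nu_-\|_2\le c(K;u_-)$. For $N\le K$ we have $\beta_N\|P_Nu_+\|_2\lesssim\mathfrak e_+/K$. For $N>K$, \eqref{dual} and \eqref{tail2} give
$$\beta_N\|P_Nu_+\|_2\lesssim c(K;u_-)+\eta^4\mathfrak r+K^{-2}.$$
Insert these bounds in \eqref{y} when $N\ge2^{12}N_1$. For smaller $N$, use $\beta_Ny_N\lesssim N_1^3K^{-2}\le K^{-3/2}$. Absorbing $\eta^4\mathfrak r$ gives \eqref{r}.
\end{proof}

\subsection{The energy truncated in time frequency}
\begin{proof}[Proof of Proposition \ref{MP}]
{\bf Step 1. The energy inequality.} Write $\Pi=\Pi_{\le K}$ and $U=\Pi u$. Then $U_t+(U_{xx}+\Pi F)_x=0$. The function $\mathcal E(t)=\int(\frac12U_x^2-\frac16\zeta U^6)$ satisfies $\mathcal E(\pm\infty)=\frac12\mathfrak e_\pm^2$ and
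$$\mathcal E'=\int(\Pi F-\zeta U^5)U_t-\frac{\zeta'}6\int U^6.$$
The equation gives $\|P_{\le1}(u(t)-u(t'))\|_2\lesssim|t-t'|^{1/2}+|t-t'|$. With (H2), this yields $\|U(t)-u(t)\|_2\lesssim\eta$. Since $M<M(Q)$, \eqref{GN} implies $\frac16\int U^6\le C_0\mathcal E$ for some $C_0=C_0(M)$.

Let $\omega=1$ for $t\le\sup I$, and $\omega=e^{C_0(\zeta-1)}$ for $t\ge\sup I$. By the monotonicity in (H1), $\omega'\mathcal E-\frac16\omega\zeta'\int U^6\le0$. Integrating $(\omega\mathcal E)'$, we obtain
\begin{equation}\label{en}
\mathfrak e_+^2\lesssim\mathfrak e_-^2+|\mathcal R|,\qquad\mathcal R=\iint\omega\big[\Pi(\zeta u^5)-\zeta(\Pi u)^5\big]\Pi u_t.
\end{equation}

{\bf Step 2. The error term.} The function $\omega$ is Gevrey of class $5/4$, and it satisfies the same bound as $\zeta$ in \eqref{tail1}. In $\mathcal R$, write $u=a+r$ and replace $a,\zeta,\omega$ by their images $\tilde a,\tilde\zeta,\tilde\omega$ under $\Pi_{\le K/32}$. We have $\|u\|_{5,10}\lesssim T$, and $\|\Pi u_t\|_{\infty,2}\lesssim K^2T$ by \eqref{linN}. By \eqref{tail1} and \eqref{tail2}, the replacement changes $\mathcal R$ by
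$$O(K^2T^6e_{K/32})=O(K^{-1}).$$

The bracket in $\mathcal R$ now vanishes if $u$ is replaced there by $\tilde a+\Pi_{\le K/4}r$, because all time frequencies are then below $K^3$. So every remaining term of the dyadic expansion contains a piece of $r$ with index at least $K/2$. Let $N$ be the largest index in such a term. Time frequencies sum to zero, so a nonzero term contains a second piece $r_{N'}$ with $N/4\le N'\le N$.

Apply \eqref{six} with these two pieces in $Y$ and the four other factors in $Z$, after moving the outer $\Pi$ to the last factor. On both spaces, $\Pi$ and multiplication by $\tilde\zeta$ or $\tilde\omega$ have norm $O(1)$, while $\Pi\partial_t$ has norm $O(K^3)$. Therefore
$$|\mathcal R|\lesssim K^{-1}+K^3\sum_{N\ge K/2}N^{-2}(N/K)^{1/2}\mathfrak r^2\,\eta^4N\lesssim K^{-1}+\eta^4K^2\mathfrak r^2.$$
Combine this with \eqref{en}, \eqref{r} and $\mathfrak e_-\lesssim Kc(K;u_-)$. We get
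$$\mathfrak e_+^2\lesssim K^2c(K;u_-)^2+\eta^4\mathfrak e_+^2+K^{-1},$$
which gives \eqref{main} for small $\eta$.
\end{proof}

\section{Global existence below the ground state}
Theorem \ref{MT} follows at once from Propositions \ref{Pglob} and \ref{Phalf} below.

\subsection{Global existence below twice the critical mass}
\begin{proposition}\label{Pglob}
If $M=M(u_0)<\min(2M_c,M(Q))$, the solution of \eqref{CP} is global and satisfies \eqref{growth}.
\end{proposition}

\begin{proof}
We may assume $M>0$ and, by reflection, consider the forward lifespan $[0,T_{\max})$. Fix a small $\eta$ as in Proposition \ref{MP}, and let $A\ge1$. We claim that for all large $n$,
\begin{equation}\label{claim}
\|P_{>2^n}u(t)\|_2<\eta/2\qquad\text{for }0\le t<\min(T_{\max},2^{An}).
\end{equation}
By (a) and scaling, this implies $T_{\max}=\infty$ and $\|u\|_{S([0,2^{An}])}^5\lesssim2^{(A+3)n}$. Since $A$ is arbitrary, \eqref{growth} follows.

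Let $\vartheta$ be a nondecreasing function of Gevrey class $5/4$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Redefine $u$ for $t<0$ by solving \eqref{CPz} with $\zeta=\vartheta(t/\delta_0)$, where $\delta_0$ is so small that $\|u\|_{S([-\delta_0,0])}\le1$. This defines one fixed state $u_-\in L^2$, and we write $c(N)=c(N;u_-)$. By compactness, $\sup_{t\le0}\|P_{>N}u(t)\|_2\to0$ as $N\to\infty$.

Suppose that \eqref{claim} fails for arbitrarily large $n$. For each integer $j\in[n/2,n]$ there is then a first time $t_j\in(0,2^{An})$ with $\|P_{>2^j}u(t_j)\|_2=\eta/2$. Put $s_j=2^{3j}t_j$ and
$$u^j(t,x)=2^{-j/2}u(2^{-3j}t,2^{-j}x),\qquad t\le s_j.$$
Continue $u^j$ after $s_j$ by \eqref{CPz} with $\zeta=\vartheta((s_j-t)/\eta^{10})$. By (a) and \eqref{lin}, this continuation differs from the free evolution by $O(\eta^5)$ in $L^2$. Thus $\|P_{>1}u^j_+\|_2\ge\eta/4$. Moreover (H1) and (H2) hold with $I=[0,s_j]$, $T=2^{(A+4)n}$, and $\Gamma$ independent of $j$ and $n$.

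Let $K\sim\sqrt{An}$ be the least power of $2$ above $(\log T)^{1/2}$. For every $K'\ge K$, Proposition \ref{MP} gives
$$\|\partial_xP_{\le K'}u^j_+\|_2\lesssim K'c(2^jK')+(K')^{-1/2}.$$
In particular $\|P_{K'}u^j_+\|_2\lesssim c(2^jK')+(K')^{-3/2}$. Since $\sum_Nc(N)^2<\infty$, we deduce that $\|P_{>K}u^j_+\|_2\to0$ as $n\to\infty$, uniformly in $j$. Hence
$$\eta/4\le\|P_{>1}u^j_+\|_2\lesssim Kc(2^jK)+o(1).$$
Squaring and summing over $j\in[n/2,n]$, we find
$$\sum_{N\ge2^{n/2}}c(N)^2\gtrsim\frac{n\eta^2}{K^2}\gtrsim\frac{\eta^2}A.$$
The left side tends to $0$ as $n\to\infty$. This contradiction proves \eqref{claim}.
\end{proof}

\subsection{A lower bound for the critical mass}\label{S62}
It remains to show that $2M_c\ge M(Q)$. We make no attempt to optimize this bound. For a function $f$, set
$$e=\tfrac12f_x^2-\tfrac16f^6,\qquad\mathsf j=3f_x^2-\tfrac53f^6,\qquad\mathsf k=\tfrac32f_{xx}^2-10f^4f_x^2+\tfrac12f^{10}.$$
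Smooth solutions of \eqref{CP} satisfy \eqref{kato} and $(\partial_t+\partial_x^3)e=\partial_x\mathsf k$. We start with a focusing version of the inequality in \cite{T}. It covers masses up to $M(Q)/2$, because $M(Q)^2/4=3\pi^2/16<3$.

\begin{lemma}\label{LTao}
If $f\in H^2$ is real and $M(f)^2\le3$, then
$$\int f^2\int\mathsf k-\int e\int\mathsf j\ge\frac1{50}\Big(\int f^6\Big)^2.$$
\end{lemma}

\begin{proof}
Let $m=\int f^2>0$, $A=\int f_x^2$, $B=\int f^6$ and $H=\int f^4f_x^2$. Put
$$R=f_{xx}+\frac Amf,\qquad g(x)=\frac12\int\operatorname{sgn}(x-y)f^4(y)\,dy,\qquad\Phi=3gf_x+\frac{17}{10}f^5.$$
We have $g'=f^4$ and $g^2\le mB/4$. Integration by parts gives
$$\int R\Phi=-10H+\frac{AB}{5m},\qquad\int\Phi^2\le\frac94mAB+\frac{119}{100}\int f^{10}.$$
The left side of the lemma, divided by $m$, equals
$$\frac32\int R^2-10H+\frac{4AB}{3m}+\frac12\int f^{10}-\frac{5B^2}{18m}.$$
Since $\frac32R^2+R\Phi\ge-\frac16\Phi^2$, this is at least
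$$\Big(\frac{17}{15}-\frac38m^2\Big)\frac{AB}m+\frac{181}{600}\int f^{10}-\frac{5B^2}{18m}.$$
The first term is nonnegative, $\int f^{10}\ge B^2/m$, and $\frac{181}{600}-\frac5{18}>\frac1{50}$.
\end{proof}

\begin{lemma}\label{Ldec}
If $v$ is an $H^1$ solution of \eqref{CP} with $M(v)^2\le3$, then $T^{-1}\int_0^T\!\int v^6\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{GN}, $v$ is global and bounded in $H^1$. Constants here may depend on this bound. Let $0\le\chi\le1$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-1+\epsilon,1-\epsilon]$. For large $R$, put $\chi_s=\chi((\cdot-s)/R)$. Define an odd function $\phi=O(R)$ by $\phi'(x-y)=R^{-1}\int\chi_s^2(x)\chi_s^2(y)\,ds$. For smooth solutions,
$$-\frac d{dt}\iint\phi(x-y)e(x)v^2(y)=\frac1R\int\Big(\int\chi_s^2v^2\int\chi_s^2\mathsf k-\int\chi_s^2e\int\chi_s^2\mathsf j\Big)ds.$$
We have $\int\chi_s^2v^2=M(\chi_sv)$. After integration by parts, the other three inner integrals differ from the corresponding quantities for $f=\chi_sv$ by at most
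$$C\int\big(\one_{0<\chi_s<1}+C_\epsilon R^{-1}\one_{|x-s|\le R}\big)(v^2+v_x^2).$$
By Lemma \ref{LTao}, the right side of the identity is therefore at least
$$\frac1{50R}\int\Big(\int\chi_s^6v^6\Big)^2ds-C\epsilon-\frac{C_\epsilon}R\ge c\|v\|_{L^\infty_x}^{16}-C\epsilon-\frac{C_\epsilon}R.$$
Here we used that $|v|\ge\frac12\|v\|_{L^\infty_x}$ on an interval of length comparable to $\|v\|_{L^\infty_x}^2$. Hence
$$\frac1T\int_0^T\|v\|_{L^\infty_x}^{16}\,dt\lesssim\frac RT+\epsilon+\frac{C_\epsilon}R.$$
This extends to $H^1$ solutions by approximation. Let $T\to\infty$, then $R\to\infty$, then $\epsilon\to0$. We conclude using $\int v^6\le M(v)\|v\|_{L^\infty_x}^4$.
\end{proof}

\begin{proposition}\label{Phalf}
We have $M_c\ge M(Q)/2$.
\end{proposition}

\begin{proof}
Suppose not. Let $u,\nu,x$ be given by Theorem \ref{AP}, and let $\mathcal K$ be the closure of the rescaled orbit. By Proposition \ref{Pglob}, \emph{every solution of mass $M_c$ is global}. Hence, on bounded time intervals, the solutions with data in $\mathcal K$ form a compact subset of $C_tL^2_x\cap L^6_{t,x}$. The $L^6_{t,x}$ norm is controlled here by interpolation between $L^5_xL^{10}_t$ and $L^\infty_xL^2_t$.

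{\bf Step 1. An averaged $H^1$ bound.} Set $t_0=0$, $\nu_j=\nu(t_j)$ and $t_{j+1}=t_j+\nu_j^{-3}$. By compactness, on $[t_j,t_{j+1}]$ we have
$$\nu(t)\sim\nu_j,\qquad|x(t)-x(t_j)|\lesssim\nu_j^{-1},\qquad\int_{t_j}^{t_{j+1}}\!\!\int u^6\sim\nu_j^{-1}.$$
Since $u$ is continuous in $L^2$, $\nu$ is locally bounded, so $t_j\to\infty$. Put $d_n=\sum_{j<n}\nu_j^{-1}\ge t_n^{1/3}$, and choose $R_n\sim d_n$ with $R_n\ge d_n+\sup_{[0,t_n]}|x(t)|$.

Test \eqref{kato}, which holds for $L^2$ solutions by approximation, against a smooth increasing step at scale $R_n$. This gives $\int_0^{t_n}\int_{|x|\le R_n}u_x^2\lesssim d_n$. So for a large constant $C_1$, the function
$$g_n(t)=\int_0^t\Big(C_1\int u^6-\int_{|x|\le R_n}u_x^2\Big)dt'$$
satisfies $g_n(t_n)\gtrsim d_n$. Let $s_n$ minimize $g_n$ on $[0,t_n]$. Then
\begin{equation}\label{sun}
\int_{s_n}^{t_n}\!\!\int u^6\gtrsim d_n,\qquad\int_{s_n}^t\int_{|x|\le R_n}u_x^2\le C_1\int_{s_n}^t\int u^6\quad(s_n\le t\le t_n).
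\end{equation}

{\bf Step 2. Passage to the limit.} Let $\kappa_n=\nu(s_n)$ and
$$u_n(t,x)=\kappa_n^{-1/2}u\big(s_n+\kappa_n^{-3}t,\ x(s_n)+\kappa_n^{-1}x\big).$$
We claim that $\kappa_nd_n\to\infty$. Otherwise, along a subsequence, $\kappa_n\to0$ and $\kappa_n^3s_n$ is bounded. The functions $u_n(-\kappa_n^3s_n)$ would then lie in a compact subset of $L^2$. But they are rescalings of $u(0)$ which converge weakly to $0$, a contradiction.

Along a subsequence, $u_n$ converges on bounded time intervals to a solution $v$ of mass $M_c$. The first inequality in \eqref{sun} shows that the integral of $u_n^6$ over $[0,\kappa_n^3(t_n-s_n)]\times\R$ tends to infinity. Hence $\kappa_n^3(t_n-s_n)\to\infty$. The second inequality and weak lower semicontinuity then give
$$\int_0^T\!\!\int v_x^2\le C_1\int_0^T\!\!\int v^6\qquad\text{for all }T>0.$$
Thus $v(t)\in H^1$ for some $t$, and so for all $t$. By \eqref{GN}, $\int v_x^2\ge2E(v)>0$. The last display now contradicts Lemma \ref{Ldec}.
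\end{proof}

By Proposition \ref{Phalf}, $\min(2M_c,M(Q))=M(Q)$. Proposition \ref{Pglob} then completes the proof of Theorem \ref{MT}.

\end{document}
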